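# Exact Simulation of Multivariate Diffusions with Invertible Particle Flow

Claude

*Autonomous unpublished manuscript*

**Abstract**—A basic difficulty in Monte Carlo inference for continuous-time models is that the state can rarely be propagated without discretization error. Exact samplers with finite expected cost are known for diffusions that can be transformed to have additive noise. The known exact sampler for general multivariate diffusions needs smooth coefficients and has infinite expected running time. In this paper, we construct an exact sampler with finite expected cost for elliptic diffusions in any dimension. Particles are moved by affine flows whose parameters are frozen at auxiliary points, so the maps are invertible and the weights explicit. We taper the flow densities so that every weight lies between zero and one and can serve as an acceptance probability. The sampler uses no derivatives of the coefficients. The drift need only be measurable, and for a uniformly Hölder diffusion matrix the cost is polynomial in the dimension. We also identify the precise regularity required: over the time-dependent diffusion matrices with a given modulus of continuity, exact simulation with finite expected cost is possible if and only if the modulus satisfies Dini's condition.

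## I. Introduction

Diffusion processes describe the evolution of the state in many tracking, financial and biological models. Monte Carlo algorithms for these models, including particle filters, must draw the state at a later time given its current value. The usual approach is to discretize time. This introduces a bias, and reducing the bias to $\epsilon$ with a scheme of fixed order costs a power of $1/\epsilon$.

Exact simulation removes the bias altogether. The algorithms introduced by Beskos, Papaspiliopoulos and Roberts [1], [2] perform rejection sampling on path space using Girsanov's theorem. They first change variables to make the diffusion matrix constant. This is generally possible only in one dimension [3], and without it the target and proposal laws on path space are singular. Blanchet and Zhang [4] gave the first exact sampler for general multivariate elliptic diffusions with smooth coefficients. It terminates almost surely, but its expected running time is infinite. Their work leaves open whether a finite expected cost can be achieved.

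We answer this question using a construction that resembles the particle flow particle filter of Li and Coates [5]. They compute the parameters of a flow at an auxiliary point instead of at the particle being moved. The flow is then an invertible affine map with an explicit Jacobian, and an exact importance weight corrects for all of its approximations. Our weights likewise correct for the error of time discretization. Freezing the coefficients alone gives weights that are signed and unbounded, and our main task is to place them in $[0,1]$.

The contributions are as follows:

(i) We give an exact sampler for non-explosive elliptic diffusions with a locally Hölder diffusion matrix and a locally bounded measurable drift, given bounds on the local constants. Its expected cost is finite under mild growth and moment conditions.

(ii) For uniformly $\alpha$-Hölder coefficients in dimension $d$, we bound the expected number of coefficient evaluations over a horizon $T$ by $O(1+Td^{1+2/\alpha})$. We show that some power of $d$ is unavoidable.

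(iii) We prove that Dini continuity is the exact threshold for finite expected cost.

(iv) For uniformly regular coefficients, we obtain bounded, nonnegative, unbiased estimates of the transition density, and exact samples from diffusion bridges.

Earlier work is discussed next. Section II states the problem and Section III introduces the flows. Section IV presents the sampler and proves that it is exact. Section V applies it to specific model classes and proves the lower bounds, and Section VI concludes.

### A. Related Work

The Girsanov approach has been extended to unbounded drifts by localization [6], and applied to likelihood inference [7] and particle filtering [8]. Chen, Chewi, Rakhlin and Zhang [9] have recently used exact simulation of diffusions to obtain faster log-concave samplers. A Girsanov change of measure alters only the drift, so it cannot account for a general state-dependent diffusion matrix.

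The closest result to ours is that of Blanchet and Zhang [4], who combine pathwise approximations from rough path theory with multilevel randomization and Bernoulli factories. We use none of these tools. We know of no earlier exact sampler with finite expected cost for general multivariate elliptic diffusions.

A different line of research constructs unbiased estimators of expectations. It uses randomized multilevel schemes [10], or frozen coefficients on a random time grid [11]–[13]. These methods produce signed weights and do not produce samples. There is no general procedure for making a signed unbiased estimator nonnegative [14].

Several of our ingredients are classical. Freezing coefficients at the end point is Levi's parametrix method [15], and Lemma IV.4 follows the way Bass and Perkins [16] apply it to martingale problems. Choosing a trial kernel with a nonnegative residual is the basis of Green's function Monte Carlo [17]. It also underlies the random walks of Ermakov, Nekrutkin and Sipin [18] for equations with smooth variable coefficients. Our taper resembles the barriers of Krylov and Safonov [19]. The lower bound was suggested by the singular transition laws of Fabes and Kenig [20]. What we add is a derivative-free kernel whose residual is nonnegative and is dominated by an affine-flow proposal, with constants that do not depend on the dimension.

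## II. Problem Statement

Let $D\subseteq\mathbb R^d$ be open and let $\mathcal S=[0,T]\times D$. The state follows

$$dX_t=b(t,X_t)\,dt+\sigma(t,X_t)\,dB_t,\qquad X_0=x_0. \tag{1}$$

The matrix $a=\sigma\sigma^{\mathsf T}$ is continuous and positive definite on $\mathcal S$, and $b$ is Borel and locally bounded. The weak solution is then unique and strong Markov until it leaves $D$ or explodes [21]. We assume that, from every starting point, neither happens by time $T$. The space-time generator is

$$\mathcal G=\partial_t+\tfrac12\operatorname{tr}(a\nabla^2)+b\cdot\nabla .$$

The task is to output a random vector with exactly the law of $X_T$. By the Markov property, repeated calls then give exact samples at any finite set of times.

For points $p=(t_p,z)$ and $q=(t_q,y)$ of $\mathcal S$ with $t_p<t_q$, let $\sigma_q$ be the Cholesky factor of $a(q)$. We write

$$s=t_q-t_p,\qquad \theta=T-t_p,\qquad \zeta=\sigma_q^{-1}(z-y),\qquad \rho=|\zeta|^2/s,$$

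$$A=\sigma_q^{-1}a(p)\,\sigma_q^{-\mathsf T},\qquad \beta=\sigma_q^{-1}b(p).$$

Matrix norms are operator norms.

Like other rejection samplers, ours needs prior bounds on the model. A *profile* is a $C^1$ function $r:(0,\infty)\to(0,\infty)$ such that

$$0\le s\,r'(s)\le \tfrac12 r(s),\qquad \Lambda(s):=\int_0^s r(t)^{-2}\,dt<\infty . \tag{2}$$

Set $w(s)=s/r(s)^2$. By (2), $w$ is nondecreasing, $\Lambda$ is concave, and $w\le\Lambda$.

**Assumption 1.** We are given a profile $r$ and a continuous function $h:\mathcal S\to(0,\infty)$ with $d\,\Lambda(h(q))\le 1/2000$ for all $q$. Whenever $p,q\in\mathcal S$ satisfy $0<s<h(q)$ and $|\zeta|<r(s)$,

$$\|A-I\|\le w(s),\qquad |\beta|^2\le \frac{d\,s}{r(s)^4},\qquad \Big|\frac{h(q)}{h(p)}-1\Big|\le\frac1{100}. \tag{3}$$

The function $h$ is a local time scale. Section V constructs $r$ and $h$ from ordinary continuity assumptions.

We work in exact real arithmetic, with uniform and Gaussian random variables available. A *query* at $q=(t,y)$ reports whether $y\in D$ and, if so, returns $a(q)$, $b(q)$ and $h(q)$. The number of queries is denoted by $N$.

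## III. Particle Flows with Frozen Parameters

### A. The flows

Fix an auxiliary point $q=(t_q,y)$ and draw $\xi\sim\mathcal N(0,I)$. Consider the pseudo-time flow $d\eta_\lambda/d\lambda=\sigma_q\xi$ with $\eta_0=y$. Since $\sigma_q$ does not depend on the moving particle, the map $\xi\mapsto\eta_\lambda$ is affine and invertible, with Jacobian determinant $\lambda^d\det\sigma_q$. At $\lambda=\sqrt s$, the density of the particle at $z$ is

$$g(p,q)=(2\pi s)^{-d/2}(\det\sigma_q)^{-1}e^{-\rho/2}. \tag{4}$$

This is smooth in $p$ however rough $a$ may be.

For proposals we run the flow slightly longer, to $\lambda=\sqrt{(1+1/d)s}$. Freezing it at $p$ or at $q$ gives the forward and backward densities

$$\hat g(p,q)=\mathcal N\big(y;\,z,(1+\tfrac1d)s\,a(p)\big),\qquad \check g(p,q)=\mathcal N\big(z;\,y,(1+\tfrac1d)s\,a(q)\big).$$

### B. The parametrix series

Throughout, $\mathcal G$ acts on the first argument $p$. The parametrix method expands the transition density as

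$$g+g\otimes\mathcal Gg+g\otimes\mathcal Gg\otimes\mathcal Gg+\cdots,$$

where $\otimes$ integrates over an intermediate point of $\mathcal S$. Each term can be estimated by a chain of flows with exact weights. The residual $\mathcal Gg$ changes sign, however, so the series is not a mixture from which we could sample. We now replace $g$ by a kernel with a nonnegative residual.

## IV. Exact Simulation with Invertible Mapping

### A. The sampler

Define the taper $\phi$, the tapered kernel $u$ and its residual $R$ by

$$\phi=\Big(1-2d\Lambda(s)-\frac{s}{h(q)}-\frac{|\zeta|^2}{r(s)^2}\Big)_+,\qquad u=g\phi^3,\qquad R=\mathcal Gu. \tag{5}$$

For $s>0$, $u$ is $C^1$ in $t_p$ and $C^2$ in $z$. Both $u$ and $R$ vanish where $\phi=0$. Where $\phi>0$, the bounds (3) hold and

$$w(s)\le\Lambda(s)\le \frac1{2000\,d}. \tag{6}$$

The sampler advances between the rings of a random clock with rate $\kappa$, where

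$$k_p(s)=\frac1{h(p)}+\frac{2d}{r(s)^2},\qquad \kappa(p)=100\,k_p(T-t_p).$$

To account for the clock, set

$$J=\exp\Big(-\frac{101\,s}{h(q)}-200d\,[\Lambda(\theta)-\Lambda(\theta-s)]\Big),\qquad v=Ju,\qquad H=(\mathcal G-\kappa(p))v .$$

Since $\theta-s=T-t_q$ does not depend on $p$, differentiation gives

$$H=J\Big[R+\Big(\frac{101}{h(q)}-\frac{100}{h(p)}\Big)u\Big]. \tag{7}$$

All these kernels are set to zero when $t_q\le t_p$.

The proposal $Q(p,\cdot)$ first draws a lag $s\in(0,\theta]$. On $(0,\theta)$ the lag has hazard rate

$$\gamma(s)=100\Big[\frac1{h(p)}+\frac{2d}{r(s)^2}+\frac{2d}{r(\theta-s)^2}\Big]. \tag{8}$$

With $\Gamma(s)=\exp(-\int_0^s\gamma)$, it therefore has density $\gamma\Gamma$ on $(0,\theta)$ and an atom of mass $\Gamma(\theta)$ at $\theta$. The position $y$ is then drawn from the forward flow, with density $\hat g$.

The weights are

$$W_0=\frac{v\,c}{2},\qquad W_1=\frac{2Hc}{\kappa(p)},\qquad c(p,q)=\begin{cases}\dfrac{\kappa(q)}{\gamma(s)\Gamma(s)\,\hat g}, & t_q<T,\\[2ex] \dfrac1{\Gamma(\theta)\,\hat g}, & t_q=T.\end{cases} \tag{9}$$

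Both weights are zero if $y\notin D$.

---

**Algorithm 1:** Exact simulation with invertible particle flow.

1. Set $p=(0,x_0)$.
2. If $t_p=T$, return the position of $p$.
3. Draw $q\sim Q(p,\cdot)$. With probability $1-W_0(p,q)$, repeat line 3.
4. Toss a fair coin. On heads, set $p=q$ and go to line 2.
5. If $t_q=T$, go to line 3.
6. Draw $q'\sim Q(q,\cdot)$. With probability $1-W_1(q,q')$, go to line 3.
7. Set $q=q'$ and go to line 4.

---

We first show that the weights are probabilities. The following lemma compares the flows.

**Lemma IV.1.** *Where $\phi>0$, we have $g\le1.65\,\hat g$ and $(1+\rho/d)\,g\le4\hat g$. The same bounds hold with $\check g$ in place of $\hat g$.*

*Proof:* The two Jacobian determinants give

$$\frac g{\hat g}=\Big(1+\frac1d\Big)^{d/2}(\det A)^{1/2}\exp\Big(-\frac\rho2+\frac{d}{d+1}\,\frac{\zeta^{\mathsf T}A^{-1}\zeta}{2s}\Big).$$

By (3) and (6), the prefactor is at most $e^{1/2+dw/2}\le1.65$. Also $\zeta^{\mathsf T}A^{-1}\zeta/s\le\rho/(1-w)$, so the exponent is at most

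$$-\frac\rho2\cdot\frac{1-(d+1)w}{(d+1)(1-w)}\le-\frac{\rho}{5d}.$$

This proves the first bound. The second follows because $(1+x)e^{-x/5}\le5e^{-4/5}<2.25$ for $x\ge0$. For $\check g$, replace $A$ by $I$. ∎

The next lemma is the central step. The derivatives of the taper outweigh the error caused by freezing the coefficients, whatever its sign.

**Lemma IV.2.** *For all $p,q\in\mathcal S$ with $s>0$,*

$$0\le R\le\Big(\frac{32d}{r(s)^2}+\frac{12}{h(q)}\Big)\min(\hat g,\check g),\qquad 0\le H\le20\,J\,k_q(s)\,\hat g .$$

*Proof:* We may assume $\phi>0$. In the variables $(s,\zeta)$,

$$\mathcal G=-\partial_s+\tfrac12\operatorname{tr}(A\nabla^2)+\beta\cdot\nabla .$$

We have $\partial_sg=\frac12\Delta g$, $\nabla g=-\zeta g/s$ and $\nabla\phi=-2\zeta/r^2$. The product rule gives

$$R=\frac g{r^2}\Big[\phi^3F_1+3\phi^2F_2+12\,\phi\, w\,\frac{\zeta^{\mathsf T}A\zeta}{s}\Big]+\frac{3g\phi^2}{h(q)}, \tag{10}$$

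where

$$F_1=\frac1{2w}\Big[\frac{\zeta^{\mathsf T}(A-I)\zeta}{s}-\operatorname{tr}(A-I)\Big]-\frac{\beta\cdot\zeta}{w},$$

$$F_2=2d-\operatorname{tr}A-2\beta\cdot\zeta+\frac{2\zeta^{\mathsf T}A\zeta}{s}-2\rho\,\frac{sr'}{r}.$$

By (3), $|\beta\cdot\zeta|\le w\sqrt{d\rho}\le w(d+\rho)/2$. Together with $\|A-I\|\le w$ and (2), this yields

$$|F_1|\le d+\rho,\qquad (1-3w)(d+\rho)\le F_2\le(2+3w)(d+\rho).$$

Since $\phi\le1$ and $w\le1/2000$, the bracket in (10) is at least $\phi^2(2-9w)(d+\rho)\ge0$. It is at most

$$\big[7+9w+12w(1+w)\big](d+\rho)\le8(d+\rho).$$

Lemma IV.1 now gives the bounds on $R$.

By (3), the coefficient of $u$ in (7) lies in $[0,2/h(q)]$. Hence

$$0\le H\le J\Big(\frac{32d}{r^2}+\frac{20}{h(q)}\Big)\hat g\le20\,Jk_q(s)\,\hat g .\qquad ∎$$

**Lemma IV.3.** *The weights $W_0$ and $W_1$ take values in $[0,1]$.*

*Proof:* They are nonnegative by Lemma IV.2. For the upper bounds, assume $\phi>0$. By (3) and (6),

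$$k_q\le \frac{k_p}{0.99},\qquad \frac{J}{\Gamma(s)}\le e^{200d\Lambda(s)}\le e^{0.1}.$$

If $t_q=T$, then $s=\theta$. Lemmas IV.1 and IV.2 give $W_0\le1.65\,e^{0.1}/2<1$ and $W_1\le40\,e^{0.1}/99<1$.

Now let $t_q<T$. Then $\kappa(q)=100\,k_q(\theta-s)\le\gamma(s)/0.99$, so $W_0\le1.65\,e^{0.1}/1.98<1$.

The function $s\,k_p(s)=s/h(p)+2d\,w(s)$ is nondecreasing. Therefore $1/k_p(s)\ge s/(\theta k_p(\theta))$. Adding the same inequality for $\theta-s$ and rearranging gives

$$\frac{k_p(s)\,k_p(\theta-s)}{k_p(\theta)}\le k_p(s)+k_p(\theta-s)\le\frac{\gamma(s)}{50}.$$

It follows that

$$W_1\le40\,e^{0.1}\,\frac{k_q(s)\,k_q(\theta-s)}{k_p(\theta)\,\gamma(s)}\le\frac{40\,e^{0.1}}{50\,(0.99)^2}<1 .\qquad ∎$$

We next relate the kernels to the diffusion. Start $X$ at a point $p$ with $t_p<T$, and put $Z_t=\exp\big(-\int_{t_p}^t\kappa(t',X_{t'})\,dt'\big)$.

**Lemma IV.4.** *For $t\in(t_p,T]$ and every Borel function $f\ge0$ on $D$,*

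$$\mathbb E[Z_tf(X_t)]=\int v\big(p,(t,y)\big)f(y)\,dy+\mathbb E\int_{t_p}^tZ_{t'}\int H\big((t',X_{t'}),(t,y)\big)f(y)\,dy\,dt'. \tag{11}$$

*The identity also holds with $(Z,v,H)$ replaced by $(1,u,R)$.*

*Proof:* Both sides are integrals of $f$ against positive measures, so it suffices to take $f\ge0$ continuous with compact support in $D$. Define

$$U(t',z)=\int v\big((t',z),(t,y)\big)f(y)\,dy .$$

The kernel $v$ involves the coefficients only at $(t,y)$. Hence $U$ is $C^{1,2}$ for $t'<t$, and $(\mathcal G-\kappa)U=\int Hf\,dy$. By Itô's formula,

$$Z_{t_1}U(t_1,X_{t_1})-U(p)-\int_{t_p}^{t_1}Z_{t'}\,(\mathcal G-\kappa)U(t',X_{t'})\,dt' \tag{12}$$

is a local martingale in $t_1<t$. Lemmas IV.1 and IV.2 show that on $\mathcal S$,

$$0\le U\le2\sup f,\qquad 0\le(\mathcal G-\kappa)U\le C_f\big(1+r(t-t')^{-2}\big).$$

The last bound is integrable in $t'$ by (2). Thus (12) is bounded and has mean zero.

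It remains to let $t_1\uparrow t$. Put $s=t-t_1$ and substitute $y=z+\sqrt s\,\xi$ in $U(t_1,z)$. Let $s\to0$ and $z\to x\in D$. Since $w(s)\le\Lambda(s)\to0$, both $\phi$ and $J$ tend to one for each fixed $\xi$. The integrand therefore converges to $\mathcal N(\xi;0,a(t,x))f(x)$. It is dominated by a multiple of a fixed Gaussian density, because $a$ and $a^{-1}$ are bounded on the support of $f$. Hence $U(t_1,X_{t_1})\to f(X_t)$ almost surely, and bounded convergence gives (11).

The same argument applies to $(1,u,R)$, with $\kappa$ replaced by zero. ∎

These lemmas lead to the main result.

**Theorem IV.5.** *Under Assumption 1, Algorithm 1 terminates almost surely and its output has exactly the law of $X_T$. Moreover,*

$$\mathbb E N\le10+801\;\mathbb E\int_0^T\frac{dt}{h(t,X_t)} . \tag{13}$$

*Proof:* Start $X$ at $p$. Let $\tau$ be the first ring of a clock with rate $\kappa(t,X_t)$, or $T$ if there is no earlier ring. The law $\mu_p$ of $(\tau,X_\tau)$ satisfies, for Borel $F\ge0$,

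$$\int F\,d\mu_p=\mathbb E\Big[\int_{t_p}^T Z_t\,\kappa(t,X_t)F(t,X_t)\,dt+Z_TF(T,X_T)\Big].$$

On $\mathcal S$ define the measure $\nu(dq)=[\kappa(q)\,dt_q+\delta_T(dt_q)]\,dy$ and the kernels

$$V(p,dq)=v(p,q)\,\nu(dq),\qquad K(p,dq)=\frac{H(p,q)}{\kappa(p)}\,\nu(dq),$$

with $K(p,\cdot)=0$ when $t_p=T$. The factor $c$ in (9) is the density of $\nu$ with respect to $Q(p,\cdot)$ on $\{t_q>t_p\}$. Therefore

$$W_0\,Q=\tfrac12V,\qquad \tfrac12W_1\,Q=K. \tag{14}$$

Apply (11) with $f=\kappa(t,\cdot)F(t,\cdot)$ and integrate over $t$. Then add (11) at $t=T$ with $f=F(T,\cdot)$. Tonelli's theorem gives $\mu_p=V(p,\cdot)+\mu_pK$. By (14) and Lemma IV.3, $K$ has total mass at most $1/2$. Iterating the identity yields

$$\mu_p=\sum_{n\ge0}(VK^n)(p,\cdot). \tag{15}$$

An *attempt* begins each time line 3 is executed, and it succeeds if it ends with heads in line 4. A *stage* is a sequence of attempts up to the first success. By (14), an attempt succeeds with its end point in $dq$ after exactly $n$ executions of line 6 with probability $\frac14(VK^n)(p,dq)$. By (15), each attempt succeeds with probability exactly $1/4$, and the stage returns a sample from $\mu_p$.

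By the strong Markov property, the successive values of $p$ have the joint law of the points $(\tau_i\wedge T,X_{\tau_i\wedge T})$. Here the $\tau_i$ are, given $X$, the points of a Poisson process with intensity $\kappa(t,X_t)$. The path lies in a compact subset of $\mathcal S$ and $\Lambda(T)<\infty$, so there are finitely many such points. The algorithm therefore terminates, and its output has the law of $X_T$.

Let $M$ denote the expectation on the right of (13). The mean number of stages is $1+100M+200d\Lambda(T)$. Concavity of $\Lambda$ gives $200d\Lambda(T)\le(1+T/h(q))/10$ for every $q$. Averaging this along the path bounds it by $(1+M)/10$.

Because of the fair coin, an attempt makes at most two proposals on average. A stage therefore makes at most eight on average, conditionally on the past. Each proposal needs one query, as does the initial point. Thus $\mathbb EN\le1+8(1.1+100.1M)$, which implies (13). ∎

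In particular, a bootstrap particle filter that propagates its particles with Algorithm 1 has no discretization bias.

### B. Transition densities and bridges

Inference from noiseless observations also requires the transition density. The nonnegative residual gives an estimate of it that can be used in an acceptance step.

**Theorem IV.6.** *Let Assumption 1 hold with constant $h$, and let $\inf\det a>0$. Fix $t_0<T$. For all $x,y\in D$ we can generate, at uniformly bounded expected cost, a random variable $\hat\pi\in[0,C]$ whose mean $\pi(x,y)$ is a density of $X_T$ given $X_{t_0}=x$. The constant $C$ is explicit and does not depend on $x$ or $y$. For almost every $y$ under the law of $X_T$, the finite-dimensional distributions of $X$ given $X_T=y$ can be sampled exactly at finite expected cost.*

*Proof:* Let $\theta=\min(T-t_0,h/60)$. Use Algorithm 1, run from $(t_0,x)$ with horizon $T-\theta$, to draw $p_0=(T-\theta,X_{T-\theta})$. By the Markov property, it suffices to estimate the density from $p_0$.

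Put $\psi(s)=32d/r(s)^2+12/h$ and $m=\int_0^\theta\psi$. Then $m\le0.016+0.2<1/4$. Iterate the second form of Lemma IV.4. By Lemma IV.2, the remainder after $n$ iterations has mass at most $m^n$. Hence the density from $p_0$ is

$$\sum_{n\ge0}\int u(p_0,p_1)\prod_{i=1}^nR(p_i,p_{i+1})\,dp_1\cdots dp_n,\qquad p_{n+1}=(T,y). \tag{16}$$

We estimate (16) by importance sampling. Let $s_i$ be the lag from $p_i$ to $p_{i+1}$. Draw $n$ with probability $2^{-n-1}$, and draw $s_1,\dots,s_n$ independently with density $\psi/m$ on $(0,\theta)$. Set $s_0=\theta-s_1-\dots-s_n$, and return zero if $s_0\le0$.

Otherwise, let $s_j$ be the largest lag. Draw the positions of $p_1,\dots,p_j$ with the forward flow, and those of $p_n,\dots,p_{j+1}$ with the backward flow. Let $\hat\pi$ be the integrand of (16) divided by the joint sampling density. It is unbiased and nonnegative. Since $s_j\ge\theta/(n+1)$, Lemmas IV.1 and IV.2 give

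$$\hat\pi\le2^{n+2}m^n\,\check g(p_j,p_{j+1})\le\frac{4\cdot2^{-n}}{\sqrt{\inf\det a}}\Big(\frac{n+1}{2\pi\theta}\Big)^{d/2}.$$

Take $C$ to be the supremum of the right side over $n$.

For a bridge at times $t_1<\dots<t_k<T$, draw $(X_{t_1},\dots,X_{t_k})$ exactly. Accept it with probability $\hat\pi/C$, computed from $(t_k,X_{t_k})$. By Bayes' rule, the accepted vector has the required conditional law. The acceptance probability is the density of $X_T$ at $y$ divided by $C$, which is positive for almost every $y$ under the law of $X_T$. ∎

### C. Implementation and Complexity

The lag in (8) is the minimum of $\theta$ and three independent clocks. Their cumulative hazards are $100s/h(p)$, $200d\Lambda(s)$ and $200d[\Lambda(\theta)-\Lambda(\theta-s)]$, and each is sampled by inversion. The weights are given in closed form by (5), (7), (9) and (10).

A proposal therefore costs one query, $O(d^3)$ arithmetic operations and $O(1)$ evaluations of $r$, $r'$, $\Lambda$ and $\Lambda^{-1}$. For Hölder coefficients these four functions are powers. When $h$ is constant, the cost also has exponential tails.

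**Lemma IV.7.** *If $h$ is constant and $0<\epsilon<1$, then $N\le C\,(1+T/h+\log(1/\epsilon))$ with probability at least $1-\epsilon$, for an absolute constant $C$.*

*Proof:* The proposals in successive attempts are bounded by independent geometric variables of mean two. A stage makes more than $4n$ proposals only if its first $n$ attempts fail, or if the first $n$ of these variables sum to more than $4n$. Both events have probability exponentially small in $n$.

So there is an absolute $c_0>0$ such that the number $n_i$ of proposals in stage $i$ satisfies $\mathbb E[e^{c_0n_i}\mid\text{past}]\le2$. The first $k$ stages then make more than $n$ proposals with probability at most $2^ke^{-c_0n}$.

The number of stages minus one is Poisson with mean $\bar m\le0.1+100.1\,T/h$. It is at least $k$ with probability at most $e^{2\bar m-k}$. Choose $k$, and then $n$, to make both probabilities at most $\epsilon/2$. ∎

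## V. Examples and Results

We verify Assumption 1 in two settings and then prove the lower bounds. A *modulus* is a continuous, concave, nondecreasing function $\omega$ on $[0,\infty)$ with $\omega(0)=0$. It satisfies *Dini's condition* if $\int_0^1\omega(\delta)\,d\delta/\delta<\infty$.

### A. Uniformly regular coefficients

Suppose that for all $p,q\in\mathcal S$ with $s>0$ and $\delta:=\max(\sqrt s,|\zeta|)\le1$,

$$\|A-I\|\le\omega(\delta),\qquad|\beta|\le\bar b. \tag{17}$$

If $a$, $a^{-1}$ and $b$ are bounded, this follows from an ordinary modulus for $a$ in the distance $\max(|t-t'|^{1/2},|x-x'|)$, after multiplying that modulus by a constant.

**Corollary V.1.** *If (17) holds with a Dini modulus, then Assumption 1 holds with constant $h$, and $\mathbb EN<\infty$. If $\omega(\delta)=L\delta^\alpha$ with $0<\alpha\le1$, then*

$$\mathbb EN\le10+C_\alpha\,T\,d\,\big(1+(Ld)^{2/\alpha}+\bar b^2\big),$$

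*where $C_\alpha$ depends only on $\alpha$.*

*Proof:* Let $\Omega(\delta)=\delta+\delta^{-1}\int_\delta^{2\delta}\omega$. This function is $C^1$ and nondecreasing on $(0,\infty)$, and $\delta+\omega\le\Omega\le\delta+2\omega$. Define $r(s)$ by $s=r^2\Omega(r)$. Then

$$\frac{sr'}r=\frac1{2+r\Omega'(r)/\Omega(r)}\le\frac12,\qquad w=\Omega(r),\qquad \Lambda=\Omega(r)+2\int_0^r\frac{\Omega(\delta)}\delta\,d\delta<\infty .$$

Choose $h$ so that $d\Lambda(h)\le1/2000$ and $r(h)\le\min(1,\bar b^{-2})$. For $s<h$ we have $w\le1$, and so $\sqrt s\le r(s)\le1$. If also $|\zeta|<r(s)$, then (17) gives $\|A-I\|\le\omega(r)\le w$ and $|\beta|^2\le1/r\le ds/r^4$. This proves (3).

In the Hölder case, take instead

$$c_\alpha=\frac\alpha{6000},\qquad r_0=\min\Big\{1,\Big(\frac{c_\alpha}{Ld}\Big)^{1/\alpha},\frac{\sqrt{c_\alpha}}{\bar b}\Big\},\qquad h=\frac{c_\alpha r_0^2}{d},\qquad r(s)=r_0\Big(\frac sh\Big)^{\frac1{2+\alpha}}.$$

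Then $d\Lambda(h)=(2+\alpha)c_\alpha/\alpha\le1/2000$. For $s<h$,

$$w=\frac{c_\alpha}d\Big(\frac r{r_0}\Big)^\alpha\ge Lr^\alpha,\qquad \frac{ds}{r^4}\ge \frac{c_\alpha}{r_0^2}\ge\bar b^2 .$$

So (3) holds as before, and (13) gives the bound. ∎

### B. Locally regular coefficients

Now let $a$ be only locally $\alpha$-Hölder in the same distance. Let $\ell:D\to(0,1]$ be a 1-Lipschitz function with the following property. On the part of $\mathcal S$ within spatial distance $\ell(y)$ of $y$, the quantities $\|a\|$, $\|a^{-1}\|$, $|b|$ and the Hölder constant of $a$ are all at most $1/\ell(y)$.

Such a function always exists. Take half the supremum of the radii $\delta\le1$ for which the closed ball about $y$ lies in $D$ and these four quantities are at most $1/\delta$ over it.

**Corollary V.2.** *Given $\ell$, Algorithm 1 samples $X_T$ exactly, and*

$$\mathbb EN\le10+C_{\alpha,d}\;\mathbb E\int_0^T\ell(X_t)^{-10/\alpha-5/2}\,dt .$$

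*Proof:* Take $r(s)=s^{2/(4+\alpha)}$, so that $w=r^{\alpha/2}$ and $\Lambda=(4+\alpha)w/\alpha$. Define $h(q)$ by $r(h(q))=\epsilon\,\ell(y)^{5/\alpha}$. Here $\epsilon\le1$ depends only on $\alpha$ and $d$, and is small enough that $d\Lambda(h)\le1/2000$.

Suppose $s<h(q)$ and $|\zeta|<r(s)$, and write $\ell=\ell(y)$. Then $\sqrt s\le r$ and $|z-y|\le\ell^{-1/2}r\le\epsilon\ell$. Consequently,

$$\|A-I\|\le\ell^{-2}(\ell^{-1/2}r)^\alpha\le r^{\alpha/2},\qquad|\beta|^2\le\ell^{-3}\le \frac1r\le\frac{ds}{r^4}.$$

Finally, $h$ is a constant multiple of $\ell^{10/\alpha+5/2}$, and $|\ell(z)/\ell(y)-1|\le\epsilon$. The last bound in (3) therefore holds for small $\epsilon$. Apply Theorem IV.5. ∎

If $D=\mathbb R^d$ and the local constants grow polynomially, $\ell$ can be a small multiple of a negative power of $1+|x|$. The expected cost is then finite whenever each moment of $X_t$ is bounded on $[0,T]$. This covers every autonomous equation with globally Lipschitz $b$ and $\sigma$ and with $a$ bounded below by a positive multiple of $I$.

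### C. Necessity of Dini's condition

Let $\mathcal C(\omega)$ be the class of equations on $\mathbb R^d$ with $b=0$, $\frac12I\preceq a\preceq\frac32I$ and

$$\|a(t,x)-a(t',x')\|\le\omega\big(\max(|t-t'|^{1/2},|x-x'|)\big).$$

An *exact sampler* for $\mathcal C(\omega)$ is any randomized algorithm that queries $a$ adaptively and returns a sample of $X_T$ for every member of the class.

**Theorem V.3.** *Fix $d\ge1$ and $T>0$. There is an exact sampler for $\mathcal C(\omega)$ with $\mathbb EN<\infty$ on every member if and only if $\omega$ satisfies Dini's condition. If $T=1$ and $\omega(\delta)=\delta^\alpha$ with $0<\alpha\le1$, every exact sampler has $\mathbb EN\ge d^{1/(2+\alpha)}/5400$ on the input $a\equiv I$.*

*Proof:* Members of $\mathcal C(\omega)$ satisfy (17) with modulus $3\omega$, so sufficiency follows from Corollary V.1.

For the lower bounds, suppose that a member $a$ equals $I$ outside a time window. Run a sampler on $a$ and on $I$ with the same random seed. The outputs agree unless the run on $I$ queries that window. The probability that it does so is thus at least the total variation distance between the two laws of $X_T$. Over disjoint windows, these probabilities add to a lower bound on $\mathbb EN$ for the input $I$.

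Fix a smooth function $\chi$ with compact support in $(1,4)$, with $0\le\chi\le1$, $|\chi'|\le2$, and $\chi=1$ on $[2,3]$. Let $\delta_k=2^{-k}$ and $\epsilon_k=\omega(\delta_k)/3$, and set

$$a_k(t,x)=\Big[1+\epsilon_k\,\chi\Big(\frac{T-t}{\delta_k^2}\Big)\cos\frac{x^1}{\delta_k}\Big]I,$$

where $x^1$ is the first coordinate. The windows $(T-4\delta_k^2,\,T-\delta_k^2)$ are disjoint. Over a distance $\delta$, the matrix $a_k$ changes by at most $3\epsilon_k\min(1,\delta/\delta_k)$, which is at most $\omega(\delta)$ by concavity and monotonicity. So $a_k\in\mathcal C(\omega)$ for large $k$.

Under $a_k$, Itô's formula applied to $e^{-\lambda^2(t-t')/2}\cos(\lambda X^1_{t'})$ gives

$$\mathbb E\cos(\lambda X_t^1)=e^{-\lambda^2t/2}\cos(\lambda x_0^1)-\frac{\lambda^2}2\int_0^te^{-\lambda^2(t-t')/2}\,\mathbb E\big[(a_k^{11}-1)\cos(\lambda X^1_{t'})\big]dt'. \tag{18}$$

First take $\lambda=2/\delta_k$, with $k$ large and $t$ in the $k$-th window. Then

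$$|\mathbb E\cos(2X_t^1/\delta_k)|\le e^{-2t/\delta_k^2}+\epsilon_k\le\tfrac12,$$

so $\mathbb E\cos^2(X^1_t/\delta_k)\ge1/4$.

Next take $\lambda=1/\delta_k$ and $t=T$. The first term of (18) is the value under $a\equiv I$, and the integrand is nonnegative. Restricting the integral to the times where $\chi=1$ shows that the two expectations differ by at least $e^{-3/2}\epsilon_k/8\ge\epsilon_k/36$. The total variation distance is therefore at least $\epsilon_k/72$. For some $k_0$,

$$\mathbb EN\ge\frac1{216}\sum_{k\ge k_0}\omega(2^{-k}).$$

This sum diverges when Dini's condition fails.

For the last claim, let $n=\lceil d^{1/(2+\alpha)}\rceil$ and $\epsilon=n^{-\alpha/2}/6$. For $i=0,\dots,n-1$, use

$$a(t,x)=\big[1+\epsilon\,\chi\big(1+3(nt-i)\big)\big]I .$$

Over a distance $\delta$ this changes by at most $6\epsilon\min(1,n\delta^2)\le\delta^\alpha$. It equals $I$ outside the window $(i/n,(i+1)/n)$. The law of $X_1$ is $\mathcal N(x_0,(1+\upsilon)I)$ with $\upsilon\ge\epsilon/(3n)\ge1/(54\sqrt d)$. By [22, Theorem 1.1], its total variation distance from $\mathcal N(x_0,I)$ is at least $\min(1,\upsilon\sqrt d)/100\ge1/5400$. Summing over the $n$ windows completes the proof. ∎

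All the coefficients in these lower bounds are smooth. The proof is unchanged if a query also returns every derivative of $a$ at the query point.

## VI. Conclusions

We have shown that multivariate elliptic diffusions can be simulated exactly at finite expected cost, using only values of their coefficients and prior bounds on their regularity. Invertible flows with frozen parameters make the weights explicit, and the taper turns the weights into probabilities. For uniformly Hölder coefficients the cost is linear in the horizon and polynomial in the dimension. Dini's condition is necessary and sufficient for finite expected cost over the classes $\mathcal C(\omega)$.

The constants were chosen to keep the proofs short and are too conservative for direct practical use; we report no numerical experiments. Three questions remain. The exponent of the dimension is located only between $1/(2+\alpha)$ and $1+2/\alpha$. The necessity proof uses time-dependent coefficients, so autonomous equations may admit a weaker condition. Finally, degenerate diffusions are not covered, and flows linearized along a whole auxiliary trajectory, as in [5], are a natural starting point for them.

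## References

[1] A. Beskos and G. O. Roberts, "Exact simulation of diffusions," *Ann. Appl. Probab.*, vol. 15, 2005.

[2] A. Beskos, O. Papaspiliopoulos, and G. O. Roberts, "Retrospective exact simulation of diffusion sample paths with applications," *Bernoulli*, vol. 12, 2006.

[3] Y. Aït-Sahalia, "Closed-form likelihood expansions for multivariate diffusions," *Ann. Statist.*, vol. 36, 2008.

[4] J. Blanchet and F. Zhang, "Exact simulation for multivariate Itô diffusions," *Adv. Appl. Probab.*, vol. 52, 2020.

[5] Y. Li and M. Coates, "Particle filtering with invertible particle flow," *IEEE Trans. Signal Process.*, vol. 65, 2017. arXiv:1607.08799.

[6] N. Chen and Z. Huang, "Localization and exact simulation of Brownian motion-driven stochastic differential equations," *Math. Oper. Res.*, vol. 38, 2013.

[7] A. Beskos, O. Papaspiliopoulos, G. O. Roberts, and P. Fearnhead, "Exact and computationally efficient likelihood-based estimation for discretely observed diffusion processes," *J. Roy. Statist. Soc. B*, vol. 68, 2006.

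[8] P. Fearnhead, O. Papaspiliopoulos, and G. O. Roberts, "Particle filters for partially observed diffusions," *J. Roy. Statist. Soc. B*, vol. 70, 2008.

[9] F. Chen, S. Chewi, A. Rakhlin, and M. S. Zhang, "Exact simulation of diffusions and improved algorithms for log-concave sampling," arXiv:2608.05022, 2026.

[10] C.-H. Rhee and P. W. Glynn, "Unbiased estimation with square root convergence for SDE models," *Oper. Res.*, vol. 63, 2015.

[11] V. Bally and A. Kohatsu-Higa, "A probabilistic interpretation of the parametrix method," *Ann. Appl. Probab.*, vol. 25, 2015.

[12] P. Andersson and A. Kohatsu-Higa, "Unbiased simulation of stochastic differential equations using parametrix expansions," *Bernoulli*, vol. 23, 2017.

[13] P. Henry-Labordère, X. Tan, and N. Touzi, "Unbiased simulation of stochastic differential equations," *Ann. Appl. Probab.*, vol. 27, 2017.

[14] P. E. Jacob and A. H. Thiery, "On nonnegative unbiased estimators," *Ann. Statist.*, vol. 43, 2015.

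[15] A. Friedman, *Partial Differential Equations of Parabolic Type*. Prentice-Hall, 1964.

[16] R. F. Bass and E. Perkins, "A new technique for proving uniqueness for martingale problems," *Astérisque*, no. 327, 2009.

[17] M. H. Kalos, D. Levesque, and L. Verlet, "Helium at zero temperature with hard-sphere and other forces," *Phys. Rev. A*, vol. 9, 1974.

[18] S. M. Ermakov, V. V. Nekrutkin, and A. S. Sipin, *Random Processes for Classical Equations of Mathematical Physics*. Kluwer, 1989.

[19] N. V. Krylov and M. V. Safonov, "A certain property of solutions of parabolic equations with measurable coefficients," *Math. USSR Izv.*, vol. 16, 1981.

[20] E. B. Fabes and C. E. Kenig, "Examples of singular parabolic measures and singular transition probability densities," *Duke Math. J.*, vol. 48, 1981.

[21] D. W. Stroock and S. R. S. Varadhan, *Multidimensional Diffusion Processes*. Springer, 1979.

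[22] L. Devroye, A. Mehrabian, and T. Reddad, "The total variation distance between high-dimensional Gaussians with the same mean," arXiv:1810.08693, 2018.
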